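\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\ra}{\rangle}
\newcommand{\la}{\langle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\tm}{\tilde m}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Imm}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\Resp}{Res^{+}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]

\title{AGT relation for orthogonal and symplectic\\ gauge theories with matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

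\begin{document}
\maketitle

\begin{abstract}
In 2009--2010 Tachikawa and Hollands, Keller, Song proposed an AGT relation for orthogonal and symplectic gauge groups: the Nekrasov partition function with matter should be a conformal block of the algebra $W(D_n)$ with twist fields. We prove this relation for $SO(2n)$ with $2n-2$ flavours and for $Sp(n-1)$ with $2n$ flavours, for all $n$ and with arbitrary masses and equivariant parameters. The groups $SO(2n-1)$ and all smaller numbers of flavours follow by specialization.

The proof does not evaluate the instanton integrals. We construct the twist operator from a single relation with the Pfaffian current. Then we consider all ranks at once, and show that both sides are determined by their reduction to lower rank, their first residue and their growth.
\end{abstract}

\tableofcontents

\section{Introduction}

The AGT relation was discovered in 2009 \cite{AGT}. In its basic form it says that the Nekrasov partition function \cite{Nek} of the $SU(2)$ gauge theory with four flavours is a four-point Virasoro conformal block. Through this relation conformal blocks acquire explicit expansions, and so do the Painlev\'e $\tau$~functions built from them \cite{GIL,BS}. For unitary gauge groups the relation is a theorem. It was proved for $SU(2)$ in \cite{AFLT} (see \cite{CWZ} for a recent proof) and for $SU(n)$ in \cite{FL2,Negut}. The underlying action of the $W$-algebra was constructed in \cite{SV,MO}, and the super Virasoro version was obtained in \cite{BBFLT,BS}.

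For other groups much less is known. Braverman, Finkelberg and Nakajima \cite{BFN} proved the relation for simply laced groups without matter. As for matter, Tachikawa \cite{Tach} found that the conformal $SO(2n)$ and $Sp(n-1)$ theories come from a sphere with twisted punctures of type $D_n$. Hollands, Keller and Song \cite{HKS} turned this into a conjectural equality between instanton integrals and $W$-algebra blocks with twist fields, and tested it for $SO(4)$ and $Sp(1)$ at low instanton numbers. We know of no published proof. The proofs for unitary groups rely on a smooth moduli space whose fixed points are labelled by Young diagrams, and no such space is available here.

In this paper we prove the conjecture for a single gauge group of any rank. Let us write down the instanton side. Put $\ep=\ep_1+\ep_2$ and $\kappa=-\ep_1\ep_2$, and assume $\Imm\ep_1,\Imm\ep_2>0$. For a rational function $w$ without real poles define
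\begin{equation}\label{eq:G}
G[w]=\sum_{j\ge0}\frac1{j!}\Bigl(\frac{\ep x}{2\kappa}\Bigr)^{j}\Resp_{\phi_j}\cdots\Resp_{\phi_1}\ \prod_{i}w(\phi_i)\prod_{i<i'}\zeta(\phi_i-\phi_{i'})\,\zeta(\phi_i+\phi_{i'}),
\end{equation}
where
\[
\zeta(\phi)=\frac{\phi^2(\phi^2-\ep^2)}{(\phi^2-\ep_1^2)(\phi^2-\ep_2^2)}
\]
and $\Resp$ is the sum of the residues in the upper half-plane, the remaining variables being real. The Coulomb parameters $a_i$ are first taken in the strip $|\Imm a_i|<\frac12\Imm\ep$. We split the masses into two equal groups $m,\tm$ and put
\[
p(\phi)=\prod_f(\phi^2-m_f^2)(\phi^2-\tm_f^2),\qquad
Y(\phi)=\prod_i\bigl(\phi^2-(a_i+\tfrac\ep2)^2\bigr)\bigl(\phi^2-(a_i-\tfrac\ep2)^2\bigr).
\]
In the \emph{orthogonal case}, with gauge group $SO(2n)$, we have $a\in\C^n$, $m,\tm\in\C^{n-1}$ and
\begin{equation}\label{eq:ZSO}
Z=G[w],\qquad w=\phi^2\Bigl(\phi^2-\frac{\ep^2}4\Bigr)\frac{p(\phi)}{Y(\phi)}.
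\end{equation}
In the \emph{symplectic case}, with gauge group $Sp(n-1)$ of rank $n-1$, we have $a\in\C^{n-1}$, $m,\tm\in\C^{n}$ and
\begin{equation}\label{eq:ZSp}
Z=G[w]+x^{1/2}Z_{1/2}\,G[\zeta w],\quad
w=\frac{p(\phi)}{(\phi^2-\frac{\ep_1^2}4)(\phi^2-\frac{\ep_2^2}4)Y(\phi)},\quad
Z_{1/2}=\frac{2\prod_f m_f\tm_f}{\kappa\prod_i(a_i^2-\frac{\ep^2}4)}.
\end{equation}
These are the integrals of Nekrasov--Shadchin and Mari\~no--Wyllard \cite{NS,MW}. The usual instanton counting parameter $q$ is given, up to sign conventions, by $x=16q$ in the first case and by $x^{1/2}=q/4$ in the second. Our main result is the following.

\begin{thm}\label{thm:main}
In both cases, for every $n\ge1$,
\begin{equation}\label{eq:main}
Z(a,m,\tm|x)=u(x)\,(1-x)^{\frac{(n-1)\ep^2}{4\ep_1\ep_2}}\,\calF(a,m,\tm|x).
\end{equation}
The series $u(x)\in1+x\C[[x]]$ depends on the case and on $\ep_1,\ep_2$, but not on $n$, $a$, $m$, $\tm$.
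\end{thm}

Here $\calF=\la\tm|V\,x^{L}\,V|m\ra$ is the four-point conformal block of $W(D_n)$ with two twist fields $V$, and $L$ is the level in the intermediate Verma module of momentum $a$ (see Subsection \ref{ssec:chain}). This module is untwisted in the orthogonal case and twisted in the symplectic case. The equality is one of formal series in $x^{1/2}$ whose coefficients are rational functions. The prefactor plays the role of the $U(1)$ factor of \cite{AGT}, and $u$ is fixed by the abelian case $n=1$.

Let us explain the proof. The algebra $W(D_n)$ is generated by one current $R(z)$, the quantum Pfaffian. We define $V$ by requiring that it commute with $\sqrt{1+z}\,R(z)$. This one relation gives linear Ward identities for all the other currents. A relation of the same kind with the Miura operator underlies the proof in \cite{Negut} for unitary groups.

Next, the two sides of \eqref{eq:main} have three features in common.
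\begin{itemize}
\item If two masses equal $a_1\pm\ep/2$, then the rank drops by one.
\item If just one mass equals $a_1-\ep/2$, then half of the poles in $a_1$ disappear.
\item The residue at $a_1-a_2=\ep$ is a known multiple of the same function at a shifted point, and similarly at $2a_1=\ep$.
\end{itemize}
Consider the first coefficient in which the two sides differ. By the third feature the difference has no pole at $a_1-a_2=\ep$. Suppose that it has a pole at $a_1-a_2=c$. We add a Coulomb parameter $a_0=a_1-\ep$ and two masses which cancel it. One of these masses also removes the pole under consideration. So that pole must come from a pole in the next rank at $a_0-a_2=c-\ep$, and by descent there are no poles at all. The difference is then a polynomial, and growth estimates show that it is a constant.

Comparing poles is a known way to prove AGT relations. It goes back to Zamolodchikov's recursion \cite{Zam} and was developed in \cite{Pog,FL1,HJS,SB}. In those papers all residues are computed, whereas the passage to higher rank lets us use only the first one. The specialization of masses is the usual Higgsing, related to free fields for instance in \cite{AHKS}. The growth estimates use the cluster expansion, which was applied to instanton integrals in \cite{NSh,MY,Bou}, and a WKB argument of the kind used for Whittaker vectors in \cite{BBCC}.

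Section \ref{sec:alg} describes $W(D_n)$ and its untwisted and twisted Verma modules. Section \ref{sec:blocks} constructs the twist operator and establishes the required properties of the blocks. Section \ref{sec:inst} establishes the same properties for the integrals. Section \ref{sec:AGT} contains the proof of Theorem \ref{thm:main} and its corollaries, including $SO(2n-1)$ and the asymptotically free theories. Section \ref{sec:disc} lists what remains open. One residue is computed in the appendix.

\section{Algebras and representations}\label{sec:alg}

Both sides of \eqref{eq:main} are rational in $\ep_1,\ep_2$ at each order. We may therefore assume that $\ep_1/\ep_2$ is transcendental and that $\Imm\ep_1/\Imm\ep_2$ is irrational.

\subsection{The algebra $W(D_n)$}\label{ssec:W}

Consider $n$ free bosons with $[J^i_k,J^j_l]=\kappa k\,\delta_{ij}\delta_{k+l,0}$. There are two kinds of Fock modules $F_a$, each generated by a vector $|a\ra$.
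\begin{itemize}
\item In the \emph{untwisted} module all modes are integer, and $a\in\C^n$. Its root system is $D_n=\{\pm e_i\pm e_j\}$.
\item In the \emph{twisted} module the modes of $J^n$ are half-integer, and $a\in\C^{n-1}$. Its root system is $C_{n-1}=\{\pm e_i\pm e_j,\pm2e_i\}$.
\end{itemize}
In both cases $J^i_0=a_i$. We denote by $P(k)$ the dimension of level $k$, and by $\widehat F_a$ the product of all levels. For $\alpha=\pm e_i\pm e_j$ put $\nu_\alpha=1$ and $\alpha^\vee=\alpha$. For $\alpha=\pm2e_i$ put $\nu_\alpha=\frac12$ and $\alpha^\vee=\alpha/2$.

Let $J^i(z)=\sum_kJ^i_kz^{-k-1}-(n-i)\ep z^{-1}$. The Pfaffian current \cite{LF} is
\begin{equation}\label{eq:R}
R(z)=(J^1(z)-\ep\partial_z)\cdots(J^{n-1}(z)-\ep\partial_z)\,J^n(z)=\sum_kR_kz^{-k-n}.
\end{equation}
Its modes are
\begin{equation}\label{eq:Rk}
R_k=\sum_{k_1+\dots+k_n=k}\ \prod_{i=1}^n\Bigl(J^i_{k_i}+\ep\,\delta_{k_i,0}\,(k_{i+1}+\dots+k_n)\Bigr).
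\end{equation}

Each simple root $\alpha$ gives a Virasoro algebra. For $\alpha=e_i\pm e_j$ put $K_k=J^i_k\pm J^j_k$. For $\alpha=2e_{n-1}$ put $K_k=2J^{n-1}_{k/2}$ for even $k$ and $K_k=-2J^n_{k/2}$ for odd $k$. Then $[K_k,K_l]=2\kappa k\delta_{k+l,0}$ and $K_0=\alpha(a)$, and the operators
\begin{equation}\label{eq:L}
L^\alpha_k=\frac1\kappa\Bigl(\frac14\sum_l:\!K_lK_{k-l}\!:+\frac{\ep k}2K_k-\frac{\ep^2}4\delta_{k,0}\Bigr)
\end{equation}
generate the Virasoro algebra with central charge $1+6\ep^2/\ep_1\ep_2$.

The modes $R_k$ can be expressed through $L^\alpha$ and the bosons commuting with $K$. Indeed, for $\alpha=e_i-e_{i+1}$ the operator $(J^i-\ep\partial)(J^{i+1}-\ep\partial)+\kappa L^\alpha(z)$ involves only $J^i+J^{i+1}$. The root $e_{n-1}+e_n$ is obtained from $e_{n-1}-e_n$ by $J^n\mapsto-J^n$. For $\alpha=2e_{n-1}$ the modes of $(J^{n-1}-\ep\partial)J^n$ are $-\frac\kappa2L^\alpha_k$ with odd $k$.

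By definition $W(D_n)$ is the intersection, over the simple roots of $D_n$, of the vertex algebras generated by $L^\alpha$ and the bosons commuting with $K$. We use the theorem of Feigin and Frenkel \cite{FF}, \cite[Ch.~15]{FBZ}: for generic $\ep_1/\ep_2$ this algebra has the graded dimension of a vertex algebra freely generated in weights $2,4,\dots,2n-2$ and $n$.

Write $R(z)R(z')\sim\sum_{s=1}^{2n}U_s(z')(z-z')^{-s}$. The field $U_{2n-2j}$ lies in $W(D_n)$ and has weight $2j$. Its part of degree $2j$ in the bosons is a Weyl invariant polynomial without derivatives, even in $J^n$ and at most quadratic in each $J^i$. Hence it is a multiple of the elementary symmetric polynomial $\mathsf e_j\bigl((J^1)^2,\dots,(J^n)^2\bigr)$. The multiple equals $\kappa^{n-j}$ at $\ep=0$, so it is generically nonzero. These polynomials and $J^1\cdots J^n$ are the basic invariants of $D_n$. Therefore $R,U_2,U_4,\dots,U_{2n-2}$ freely generate $W(D_n)$.

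In both kinds of modules $[R_k,R_l]=\sum_s\binom{k+n-1}{s-1}(U_s)_{k+l}$. For fixed $k+l$ this is an odd polynomial in $k-l$, which we write as
\begin{equation}\label{eq:RR}
[R_k,R_l]=\sum_{j=0}^{n-1}\gamma_j\,(k-l)^{2n-2j-1}\,W^{(j)}_{k+l},\qquad W^{(0)}_k=\delta_{k,0}.
\end{equation}
The constants $\gamma_j\ne0$ are chosen so that the top degree part of $W^{(j)}_k$ is the $k$-th mode of $\mathsf e_j$. The $W^{(j)}_k$ are related to the modes of $U_{2n-2j}$ by a triangular transformation. We call $R,W^{(1)},\dots,W^{(n-1)}$ the \emph{generators}. For a generator $X$ we denote by $X^\cl$ the corresponding basic invariant.

\subsection{Verma modules}\label{ssec:Verma}

For a simple root $\alpha$, let $M^\alpha_a$ be the tensor product of the Verma module of $L^\alpha$ of weight $(\alpha(a)^2-\ep^2)/4\kappa$ and the Fock module of the remaining bosons. It is a $W(D_n)$-module, it maps to $F_a$, and it does not change under the reflection $s_\alpha$. Consequently the eigenvalues of the zero modes on $|a\ra$ are Weyl invariant polynomials. They are $\omega_j(a)=\mathsf e_j(a_1^2,a_2^2,\dots)+(\text{lower terms})$ for $W^{(j)}_0$, and $a_1\cdots a_n$ for $R_0$ in the untwisted case.

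We need the following Virasoro result \cite{TK,Fr}: on level $k$, the map $M^\alpha_a\to F_a$ has determinant proportional to
\[
d^\alpha_k(a)=\prod_{r,s\ge1}\bigl(\alpha(a)-r\ep_1-s\ep_2\bigr)^{P(k-\nu_\alpha rs)}.
\]
We use the same formula to define $d_k^\alpha$ for all positive roots.

There are $P(k)$ ordered monomials of level $k$ in the negative modes of the generators. Apply them to $|a\ra\in F_a$, and let $d_k(a)$ be the determinant of the resulting vectors. The next statement is the free field form of the Kac determinant (compare \cite{KW,KMST}). We include the proof because the signs matter.

\begin{prop}\label{prop:det}
In both kinds of modules $d_k=\mathrm{const}\cdot\prod_{\alpha>0}d^\alpha_k$, with a nonzero constant.
\end{prop}

\begin{proof}
Let $\alpha$ be simple. The quotient $d_k/d^\alpha_k$ is the determinant of the same monomials in $M^\alpha_a$, so it is an $s_\alpha$-invariant polynomial. Thus for a positive root $\beta\ne\alpha$ the orders of $d_k$ along $\beta(a)=c$ and along $(s_\alpha\beta)(a)=c$ are equal. Every positive root can be moved to a simple one through positive roots. Hence $d_k$ is divisible by $\prod_{\alpha>0}d_k^\alpha$.

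It remains to compare degrees. The top degree part of $X_{-l}$ in $a$ is $\sum_i\partial_iX^\cl(a)J^i_{-l}$, where $a_n=0$ in the twisted case. For a fixed $l$, the determinant of this linear map is proportional to the product of those $\alpha(a)$, $\alpha>0$, for which $l\in\nu_\alpha\Z$. It enters the top degree part of $d_k$ with the exponent $\sum_{r\ge1}P(k-rl)$. So $d_k\ne0$, and the degrees agree.
\end{proof}

Consider a vector annihilated by the positive modes, on which the zero modes act as on $|a\ra$. By the standard reordering argument for strong generators (see \cite{DSK,KW}), the ordered monomials span the module it generates. Moreover, every mode acts on these monomials with universal coefficients which are polynomials in the eigenvalues of the zero modes. For generic $a$ the monomials form a basis of $F_a$. Hence the same polynomials define a module for every $a$. This is the Verma module $M_a$. It depends only on the Weyl orbit of $a$, and there are maps $M_a\to M_a^\alpha\to F_a$.

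Define a transposition by $(J^i_k)^\dagger=-J^i_{-k}$ for $i<n$ and $(J^n_k)^\dagger=(-1)^{n-1}J^n_{-k}$. It gives a pairing $(\cdot,\cdot)$ of $F_{a^*}$ with $F_a$, where $a^*$ is the image of $a$ under the longest element of the Weyl group. By \eqref{eq:Rk} and \eqref{eq:RR} we have $X_k^\dagger=X_{-k}$ for all generators. The pullback of the pairing to $M_a=M_{a^*}$ is the Shapovalov form. Its determinant on level $k$ is proportional to $d_k(a)d_k(a^*)$.

\section{Vertex operators and conformal blocks}\label{sec:blocks}

\subsection{The twist operator}\label{ssec:twist}

Let $M_a$ and $M_m$ be Verma modules of opposite kinds. Put
\[
A_k=\sum_{s\ge0}\beta_sR_{k+s},\qquad\text{where}\quad\sum_{s\ge0}\beta_sz^s=\sqrt{1+z}.
\]
A \emph{twist operator} is a bilinear form $V$ on $M_a\times M_m$ such that
\begin{equation}\label{eq:V}
V(A_ku,v)=V(u,A_{-k-1/2}\,v)\qquad\text{for all }k,u,v.
\end{equation}
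The definition is symmetric in the two modules. For generic momenta, $V$ is the same thing as an operator $V\colon F_m\to\widehat F_a$ satisfying
\begin{equation}\label{eq:Vop}
\sqrt{1+z}\,R(z)\;V=V\;\sqrt{1+z}\,R(z),
\end{equation}
where the root is expanded at $z=\infty$ on the left and at $z=0$ on the right. The form is recovered as $(u,Vv)$.

Thus $V$ is a field placed at $z=-1$, near which the Pfaffian is $(z+1)^{-1/2}$ times a regular function. This is the minimal twisted puncture of \cite{Tach}. For $n=2$ the algebra is a sum of two Virasoro algebras, and $V$ is the permutation twist field used in \cite{HKS}.

\begin{thm}\label{thm:V}
For all $a$ and $m$ there is a unique twist operator with $V(|a\ra,|m\ra)=1$. Its values on ordered monomials are polynomials in $a$ and $m$.
\end{thm}

\begin{proof}
\textbf{Step 1.} We derive the Ward identities. By \eqref{eq:RR} and $(\sum\beta_sz^s)^2=1+z$,
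\[
[A_k,A_l]=\sum_j\gamma_j(k-l)^{2n-2j-1}A^{(j)}_{k+l},\qquad
A^{(j)}_k=W^{(j)}_k+W^{(j)}_{k+1}+\sum_{i<j,\ e\ge1}\beta_{ije}W^{(i)}_{k+e},
\]
with some numbers $\beta_{ije}$. Apply \eqref{eq:V} twice and compare the powers of $k-l$. This gives
\begin{equation}\label{eq:VW}
V(A^{(j)}_ku,v)=V(u,A^{(j)}_{-k-1}v).
\end{equation}
A vector of positive level is a combination of vectors $X_{-k}v'$ with $k>0$. The mode $X_{-k}$ differs from $A_{-k}$ or $A^{(j)}_{-k}$ by modes with a larger index. So \eqref{eq:V} and \eqref{eq:VW} lower the level of $v$ until $v=|m\ra$. For $v=|m\ra$ and $k>0$ they read
\begin{equation}\label{eq:Ward}
\begin{aligned}
V(A_{-k}u,|m\ra)&=\delta_{k,1/2}\,m_1\cdots m_n\,V(u,|m\ra),\\
V(A^{(j)}_{-k}u,|m\ra)&=\delta_{k,1}\,\omega_j(m)\,V(u,|m\ra),
\end{aligned}
\end{equation}
where $k=\frac12$ occurs only if $M_m$ is untwisted. These equations lower the level of $u$. Hence $V$ is determined by $V(|a\ra,|m\ra)$.

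Fix one such reduction for each pair of monomials. We get a candidate for $V$ which is polynomial in $(a,m)$, and \eqref{eq:V} becomes a set of polynomial identities. It is therefore enough to prove existence for a Zariski dense set of $(a,m)$. We take $M_m$ untwisted and use induction on $n$.

\medskip\noindent\textbf{Step 2.} Let $n=1$. In both modules
\[
[A_k,A_l]=\tfrac\kappa2(k-l)(\delta_{k+l,0}+\delta_{k+l,-1}),
\]
and $A_k\mapsto A_{-k-1/2}$ is an anti-isomorphism of the two Heisenberg algebras. In each module the $A_k$ with $k<0$ commute and generate it freely. Define $V(\cdot,|m\ra)$ by the first line of \eqref{eq:Ward}, and put
\[
V(u,A_{-l_1}\cdots A_{-l_r}|m\ra)=V(A_{l_r-1/2}\cdots A_{l_1-1/2}\,u,|m\ra),\qquad l_i\geq1.
\]
Then \eqref{eq:V} follows from the commutation relations by induction on $r$.

\medskip\noindent\textbf{Step 3.} We add a boson. Let $E$ be the operator
\begin{equation}\label{eq:E}
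E=\exp\Bigl(-\frac\ep{2\kappa}\sum_{k>0}\frac{(-1)^k}kJ^1_{-k}\Bigr)\exp\Bigl(\frac\ep{2\kappa}\sum_{k>0}\frac{(-1)^k}kJ^1_k\Bigr),
\end{equation}
combined with the shift of $J^1_0$ by $-\ep/2$. Then $[J^1_k,E]=-\frac\ep2(-1)^kE$ for all $k$. This means that $J^1(z)+\frac{\ep}{2(1+z)}$ commutes with $E$ in the sense of \eqref{eq:Vop}. Let $R'$ be the Pfaffian of $J^2,\dots,J^n$. By \eqref{eq:R},
\[
\sqrt{1+z}\,R(z)=\Bigl(J^1(z)+\frac\ep{2(1+z)}-\ep\partial_z\Bigr)\sqrt{1+z}\,R'(z).
\]
Suppose that $V'$ satisfies \eqref{eq:Vop} in rank $n-1$, in either direction. The matrix elements of both sides of \eqref{eq:Vop} for $V'$ are Laurent polynomials in $z^{1/2}$, and the same holds for $E$. So the two identities can be multiplied, and
\begin{equation}\label{eq:EV}
V=E\otimes V'\quad\text{satisfies \eqref{eq:Vop} in rank $n$, with }a_1=m_1-\tfrac\ep2.
\end{equation}

\medskip\noindent\textbf{Step 4.} We remove the restriction on $a_1$. In \eqref{eq:EV} take $m_1-m_2=-(r\ep_1+s\ep_2)$ with $r,s\geq1$, and take $m_2,\dots,m_n,a_2,\dots,a_{n-1}$ generic. Then $a$ is generic. For $\alpha=e_1-e_2$ the map $M^\alpha_m\to F_m$ is an isomorphism, so $F_m$ contains the Virasoro singular vector $\chi$ of level $rs$. It is a highest weight vector of momentum $\hat m=m+r\ep_1\alpha$.

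We claim that $V\chi\ne0$. The vector $\chi$ is a nonzero polynomial in the $J^1_{-k}-J^2_{-k}$. So it has the form $\chi_0\otimes|m_2,\dots,m_n\ra+\sum_i\chi_i\otimes v_i$, where $\chi_0\neq0$ has level $rs$ in the first boson and the $\chi_i$ have smaller levels. Since $E$ is injective, $E\chi_0$ is not a combination of the $E\chi_i$. Since also $V'|m_2,\dots,m_n\ra\ne0$, the claim follows.

Restricting $V$ to the submodule generated by $\chi$, we get a nonzero twist operator on $M_a\times M_{\hat m}$. By Step 1 it can be normalized. We have
\[
\hat m_1=a_1+\tfrac\ep2+r\ep_1,\qquad\hat m_2=a_1+\tfrac\ep2+s\ep_2,
\]
and the other coordinates of $(a,\hat m)$ are generic. As $r$ and $s$ vary, these points form a Zariski dense set.
\end{proof}

\subsection{Conformal blocks and chain vectors}\label{ssec:chain}

The \emph{chain vector} is $\psi_a(m)=V|m\ra\in\widehat F_a$. It is defined by $(u,\psi_a(m))=V(u,|m\ra)$ for $u\in M_a$. Therefore it is polynomial in $m$, and its poles are among the zeros of the $d_k(a^*)$. By \eqref{eq:Ward}, for $k>0$ it satisfies
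\begin{equation}\label{eq:chain}
\begin{aligned}
\sum_{s\ge0}\beta_sR_{k-s}\,\psi&=\delta_{k,1/2}\,m_1\cdots m_n\,\psi,\\
\Bigl(W^{(j)}_k+W^{(j)}_{k-1}+\sum_{i<j,\ e\ge1}\beta_{ije}W^{(i)}_{k-e}\Bigr)\psi&=\delta_{k,1}\,\omega_j(m)\,\psi.
\end{aligned}
\end{equation}

Let $g^{uu'}$ be the inverse of the Shapovalov matrix in a basis of level $k$ of $M_a$. The \emph{conformal block} is
\begin{equation}\label{eq:F}
\calF(a,m,\tm|x)=\sum_kx^k\sum_{u,u'}V(u,|\tm\ra)\,g^{uu'}\,V(u',|m\ra)=\bigl(\psi_{a^*}(\tm),x^L\psi_a(m)\bigr).
\end{equation}
Equivalently, it is the matrix element $\la\tm|Vx^LV|m\ra$ between highest weight vectors. In the orthogonal case $M_a$ is untwisted, and in the symplectic case it is twisted.

For example, in the symplectic case \eqref{eq:Rk} shows that the vector $R_{-1/2}|a\ra$ has norm $\frac\kappa2\prod_i(a_i^2-\frac{\ep^2}4)$. Together with \eqref{eq:Ward} this gives
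\begin{equation}\label{eq:Fhalf}
\calF_{1/2}=Z_{1/2}.
\end{equation}
Here and below a subscript $k$ on a series denotes the coefficient of $x^k$.

\subsection{Poles and reduction of rank}\label{ssec:poles}

Fix one of the two cases. Consider a family of series $f^{(n)}(a,m,\tm|x)$, $n\ge1$, with constant term $1$. We call it \emph{admissible} if it has the following four properties.

\begin{itemize}
\item[(P1)] Each $f_k$ is polynomial in $m,\tm$ and rational in $a$. It is invariant under $m\leftrightarrow\tm$ and under the Weyl groups acting on $a$, $m$ and $\tm$ separately. Its poles lie on hyperplanes $\alpha(a)=c$, where $\alpha=\pm e_i\pm e_j$ or $\pm2e_i$, $c\in\Q\ep_1+\Q\ep_2$ and $|\Imm c|\ge\Imm\ep$.

\item[(P2)] For $m_1=a_1+\frac\ep2$ and $\tm_1=a_1-\frac\ep2$, the series $f^{(n)}$ equals $f^{(n-1)}$ of the remaining variables.

\item[(P3)] Let $n\ge3$. After the substitution $m_1=a_1-\frac\ep2$, the $f_k$ have no poles along $a_1-a_2=c$ or $2a_1=c$ with $\Imm c>0$.

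\item[(P4)] Let $n\ge3$, and let $\alpha=e_1-e_2$ or $\alpha=2e_1$. Near a generic point of the hyperplane $\alpha(a)=\ep$,
\begin{equation}\label{eq:res}
f(a)=\frac{x^{\nu_\alpha}\rho_\alpha}{\alpha(a)-\ep}\,f(\hat a)+O(1),\qquad\hat a=a-\ep_2\alpha^\vee.
\end{equation}
\end{itemize}
The coefficients $\rho_\alpha$ are as follows. For $\alpha=2e_1$ it is zero in the orthogonal case, and it is the residue of $Z_{1/2}$ with respect to $2a_1-\ep$ in the symplectic case. For $\alpha=e_1-e_2$ put $\phi_0=a_2+\frac\ep2$, and let $Y'$ be the product $Y$ with $a_1,a_2$ omitted. Then
\begin{equation}\label{eq:rho}
\rho_{e_1-e_2}=\frac{p(\phi_0)}{16\,\kappa\,\ep\,Y'(\phi_0)\,\Theta(\phi_0)},
\end{equation}
where $\Theta=1$ in the orthogonal case and $\Theta(\phi)=\phi^2(\phi^2-\frac{\ep^2}4)(\phi^2-\frac{\ep_1^2}4)(\phi^2-\frac{\ep_2^2}4)$ in the symplectic case.

Multiplying a family by one series $u(x)=1+\cdots$ with constant coefficients preserves admissibility.

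\begin{prop}\label{prop:Fadm}
The family $\overline\calF^{(n)}=(1-x)^{-(n-1)\ep^2/4\kappa}\calF^{(n)}$ is admissible.
\end{prop}

\begin{proof}
Property (P1) follows from Theorem \ref{thm:V} and Proposition \ref{prop:det}.

For (P2), both twist operators in $\la\tm|Vx^LV|m\ra$ have the form \eqref{eq:EV}. By \eqref{eq:E} the first boson contributes
\[
\exp\Bigl(-\frac{\ep^2}{4\kappa}\sum_{k>0}\frac{x^k}k\Bigr)=(1-x)^{\ep^2/4\kappa},
\]
which is compensated by the prefactor.

For (P3), first let $m_1=a_1+\frac\ep2$. By \eqref{eq:EV} the vector $\psi_a(m)$ has no poles involving $a_1$. The vector $\psi_{a^*}(\tm)$ has poles only at $\alpha(a)=r\ep_1+s\ep_2$ with $\alpha>0$ and $r,s\ge1$. So $\calF$ has no poles along $a_1\pm a_j=c$ or $2a_1=c$ with $\Imm c<0$. Now apply Weyl group elements which change the signs of $a_1$ and $m_1$.

We turn to (P4). In the orthogonal case $2e_1$ is not a root, so there is no pole. Otherwise we may move $\alpha$ to a simple root. Let $a$ be a generic point of $\alpha(a)=\ep$. By Proposition \ref{prop:det}, $M_a\to M^\alpha_a$ is an isomorphism. The vector $L^\alpha_{-1}|a\ra$ is then a singular vector of level $\nu_\alpha$ and momentum $\hat a$. Since $\alpha(\hat a)=\ep_1-\ep_2$, the module $M_{\hat a}$ is irreducible. So this vector generates a submodule $M'\cong M_{\hat a}$, which lies in the kernel of the Shapovalov form.

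On level $k$ the dimension of $M'$ is $P(k-\nu_\alpha)$, and this is exactly the order of the zero of the Shapovalov determinant. Hence $M'$ is the whole kernel, and the first derivative of the form in $\alpha(a)$ is nondegenerate on $M'$. This derivative is contravariant on $M'$, so it is a multiple of the Shapovalov form of $M_{\hat a}$. It follows that $g^{uu'}$ has a simple pole, with residue proportional to the inverse form of $M_{\hat a}$. By \eqref{eq:Ward}, the restriction of $V(\cdot,|m\ra)$ to $M'$ is a multiple of the corresponding functional on $M_{\hat a}$.

This proves \eqref{eq:res} with $\rho_\alpha$ replaced by the residue of $\calF_{\nu_\alpha}$. For $\alpha=2e_1$ the two coincide by \eqref{eq:Fhalf}. For $\alpha=e_1-e_2$ the residue is computed in Appendix \ref{app}.
\end{proof}

\subsection{Large momenta}\label{ssec:large}

We shall let the parameters go to infinity along the following \emph{special rays}. Choose a subset $I\subset\{1,\dots,n-1\}$ and numbers $b_i,c_i$, $1\leq i\le n-1$, with $\Imm b_i<0$ and with distinct $b_i^2$. For $t\to+\infty$ put
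\begin{equation}\label{eq:ray}
a_i=tb_i,\qquad
(m_i,\tm_i)=\begin{cases}(tb_i+\frac\ep2,\ tc_i),&i\in I,\\ (tc_i,\ tb_i+\frac\ep2),&i\notin I.\end{cases}
\end{equation}
The remaining parameters are $a_n=0$ in the orthogonal case, and $m_n=\ep_1/2$, $\tm_n=\ep_2/2$ in the symplectic case.

\begin{prop}\label{prop:Fgrowth}
Let $a,m,\tm$ be affine functions of $t$ with slopes $a^0,m^0,\tm^0$, and suppose that $\alpha(a^0)\ne0$ for all roots. Then every coefficient of $\log\calF$ is $O(t^2)$. On a special ray with $I=\{1,\dots,n-1\}$ every coefficient is $O(t)$.
\end{prop}

\begin{proof}
Put $y^i_l=J^i_{-l}/t$ for $l>0$, so that $J^i_l/t=\kappa l\,t^{-2}\partial/\partial y^i_l$. Write $\psi_a(m)=\exp(t^2S)$, where $S=\sum_{k>0}S_k(y)$ and $S_k$ has level $k$. Divide the equation \eqref{eq:chain} for a generator $X$ by $t^{\deg X^\cl}\psi$. The result is polynomial in $t^{-1}$, $y$ and the derivatives of $S$.

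Take the equation with index $l$, and consider its component of level $k-l$. The polynomial $S_k$ enters linearly, and all other terms involve only $S_{k'}$ with $k'<k$. At $t^{-1}=0$ the linear term is
\[
\kappa l\sum_i\partial_iX^\cl(a^0)\,\frac{\partial S_k}{\partial y^i_l}+\Bigl(\text{terms with }\frac{\partial S_k}{\partial y^i_{l'}},\ l'>l\Bigr).
\]
The matrices $\partial_iX^\cl(a^0)$ are invertible, as we saw in the proof of Proposition \ref{prop:det}. So the linear system for $S_k$ is injective at $t^{-1}=0$. By induction $S$ is regular at $t=\infty$, and its limit $S^0$ is the only solution of the limiting equations. In the same way $\psi_{a^*}(\tm)=\exp(t^2\tilde S)$.

By Wick's theorem, the logarithm of the pairing \eqref{eq:F} is a sum over connected graphs, with finitely many graphs at each order in $x$. The vertices are monomials of $S$ and $\tilde S$, and every edge joins a vertex of $S$ to a vertex of $\tilde S$. A vertex contributes $t^2$ and an edge contributes $t^{-2}$. Hence $\log\calF=O(t^2)$, and the coefficient of $t^2$ is a sum over trees built from $S^0$ and $\tilde S^0$.

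Now take the special ray with $I=\{1,\dots,n-1\}$. By \eqref{eq:EV} we have $V=E\otimes\dots\otimes E\otimes V'$ on the side of $m$. So $S^0$ depends only on the variables $y^n_l$, and all edges carry the boson $J^n$. The limiting equations involve only the $X^\cl$. They are invariant under $J^n\mapsto-J^n$, because $a_n^0=0$ in the orthogonal case and $m^0_n=\tm^0_n=0$ in the symplectic case. So $S^0$ and $\tilde S^0$ are even in $y^n$, and no vertex can be a leaf. There are no trees, and $\log\calF=O(t)$.
\end{proof}

\section{Instanton partition functions}\label{sec:inst}

\subsection{Contours}\label{ssec:contours}

Let $\Sigma$ be the strip $|\Imm\phi|<\frac12\min(\Imm\ep_1,\Imm\ep_2)$. Let $C\subset\Sigma$ be a deformation of a bounded part of $\R$ which avoids the poles of $w$. Define $G_C[w]$ as in \eqref{eq:G}, taking the residues above $C$ while the remaining variables lie on $C$.

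The factors $\zeta(\phi_i\pm\phi_{i'})$ have no poles for $\phi_i,\phi_{i'}\in\Sigma$. The sum of the residues above $C$ is an integral over $C$ closed by a large semicircle. So after each step we obtain the product of the remaining $w(\phi_i)$ and a rational function which is holomorphic for $\phi_i\in\Sigma$. In particular $G_C[w]$ is well defined. It is holomorphic in the parameters of $w$ as long as the poles of $w$ stay away from $C$.

\begin{Lemma}\label{lem:cross}
Suppose that $C'$ is obtained from $C$ by crossing one simple pole $\phi_*$ of $w$. Then
\[
G_C[w]=G_{C'}[w]\pm\frac{\ep x}{2\kappa}\,\Res_{\phi_*}w\cdot G_{C'}\bigl[w(\phi)\,\zeta(\phi-\phi_*)\,\zeta(\phi+\phi_*)\bigr],
\]
with the plus sign if $\phi_*$ lies above $C$ and the minus sign otherwise.
\end{Lemma}

\begin{proof}
Move the contours of the $j$ variables one at a time. Any one of the variables can pick up the residue. After that the others have no pole at $\phi_*$, since $\zeta(0)=0$.
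\end{proof}

\begin{Lemma}\label{lem:cluster}
Let $w,w'$ be bounded on $\R$, with $w-w'\in L^1(\R)$. Then
\[
\bigl|(\log G[w]-\log G[w'])_j\bigr|\le \mathrm{const}_j\,\|w-w'\|_1\,\max\bigl(\|w\|_\infty,\|w'\|_\infty\bigr)^{j-1}.
\]
\end{Lemma}

\begin{proof}
Write $\zeta(\phi-\phi')\zeta(\phi+\phi')=1+h(\phi,\phi')$. The function $h$ is bounded on $\R^2$, and $\sup_\phi\int|h|\,d\phi'<\infty$. Expand the product in \eqref{eq:G} as a sum over graphs with edge factors $h$. The iterated residue of a graph is the product over its components. Therefore $\log G[w]$ is given by \eqref{eq:G} with the product of the $\zeta$'s replaced by the sum $H_j$ over connected graphs. Bounding each graph by a spanning tree, we get $\sup_{\phi_1}\int|H_j|\,d\phi_2\cdots d\phi_j<\infty$.

It follows that $H_j\cdot\bigl(\prod w(\phi_i)-\prod w'(\phi_i)\bigr)$ is integrable on $\R^j$. Its iterated residue is then $(2\pi i)^{-j}$ times its integral, which satisfies the stated bound.
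\end{proof}

\subsection{Poles and reduction of rank}\label{ssec:Zpoles}

\begin{prop}\label{prop:Zadm}
The family $Z^{(n)}$ is admissible.
\end{prop}

\begin{proof}
\textbf{Step 1.} We check (P1)--(P3). The symmetries and the polynomiality in the masses are clear. Every denominator in \eqref{eq:G} is proportional to $\pm\xi\pm\xi'+c$ or to $\xi+c$, where $\xi,\xi'$ are among the $\phi_i$ and $a_i$, and $c\in\Q\ep_1+\Q\ep_2$. Taking a residue preserves this form. So $Z_k$ is rational in $a$, with poles on hyperplanes of the required shape. It is holomorphic for $|\Imm a_i|<\frac12\Imm\ep$, and this domain meets every such hyperplane with $|\Imm c|<\Imm\ep$. This proves (P1).

Under the substitution in (P2) the factors containing $a_1$ cancel, both in $w$ and in $Z_{1/2}$.

If $m_1=a_1-\frac\ep2$, then the only poles of $w$ involving $a_1$ are $\pm(a_1+\frac\ep2)$, and $Z_{1/2}$ has no pole at $a_1=\frac\ep2$. So $Z_k$ is holomorphic for $\Imm a_1>-\frac12\Imm\ep$ when the other $a_i$ are real. This proves (P3).

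\medskip\noindent\textbf{Step 2.} We check (P4) for $\alpha=e_1-e_2$. By rationality it suffices to work near a point where $\phi_0=a_2+\frac\ep2$ and $a_3,a_4,\dots$ are real and generic. Put $\eta=a_1-a_2-\ep$. As $\eta\to0$, the real line is pinched between the poles $\phi_0$ (above) and $\phi_0+\eta$ (below), and between their mirror images. Move the contour across $\phi_0$ and $-\phi_0$ to a contour $C$ which is not pinched. Since $w$ is even, Lemma \ref{lem:cross} gives
\[
G[w]=G_C[w]+\frac{\ep x}{\kappa}\,\Res_{\phi_0}w\cdot G_C\bigl[w\,\zeta(\phi-\phi_0)\zeta(\phi+\phi_0)\bigr],
\]
and both functions $G_C$ are regular at $\eta=0$.

At $\eta=0$ the zeros of $Y$ coming from $a_1,a_2$ are $\phi_0,\phi_0,\phi_0+\ep,\phi_0-\ep$ and their negatives. The two factors $\zeta$ replace them by $\phi_0\pm\ep_1$, $\phi_0\pm\ep_2$ and their negatives. These are the zeros coming from $\hat a_{1,2}=\phi_0\pm\frac12(\ep_1-\ep_2)$. So the new weight is $\hat w$, the weight at the point $\hat a$. It has no poles near $\R$, and $C$ can be moved back. Further,
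\[
\Res_{\phi_0}\frac1{Y}=\frac{1+O(\eta)}{16\,\eta\,\ep^2\,\phi_0^2(\phi_0^2-\frac{\ep^2}4)\,Y'(\phi_0)}.
\]
This gives \eqref{eq:res} and \eqref{eq:rho} for $G[w]$ in both cases. For the second term of \eqref{eq:ZSp} the residue has an extra factor $\zeta(\phi_0)$. It is absorbed by the identity $\zeta(\phi_0)Z_{1/2}(a)=Z_{1/2}(\hat a)$, which holds at $\eta=0$.

\medskip\noindent\textbf{Step 3.} We check (P4) for $\alpha=2e_1$. Put $\eta=a_1-\frac\ep2$. The real line is pinched between $-\eta$ (above) and $\eta$ (below). Move the contour across $-\eta$. If the weight has a factor $\phi^2$, then its residue at $-\eta$ is $O(\eta)$, and $G$ is regular at $\eta=0$. This settles the orthogonal case.

In the symplectic case we have $\zeta w=\hat w$ at $\eta=0$. The weight $\zeta w$ has a factor $\phi^2$, so
\[
x^{1/2}Z_{1/2}(a)\,G[\zeta w]=x^{1/2}Z_{1/2}(a)\,G[\hat w]+O(1).
\]
For the first term of \eqref{eq:ZSp}, Lemma \ref{lem:cross} gives
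\[
G[w]=\frac{\ep x}{2\kappa}\,\Res_{-\eta}w\cdot G[\zeta\hat w]+O(1).
\]
Put $\Pi=\prod_fm_f\tm_f\big/\prod_{i\ge2}(a_i^2-\frac{\ep^2}4)$. Then
\[
\frac\ep{2\kappa}\Res_{-\eta}w=\frac{4\Pi^2}{\kappa^3\ep\eta}+O(1),\qquad
Z_{1/2}(a)=\frac{2\Pi}{\kappa\ep\eta}+O(1),\qquad
Z_{1/2}(\hat a)=\frac{2\Pi}{\kappa^2}+O(\eta).
\]
Hence $G[w]=x\,Z_{1/2}(a)Z_{1/2}(\hat a)\,G[\zeta\hat w]+O(1)$. Adding the two terms, we get
\[
Z(a)=x^{1/2}Z_{1/2}(a)\,Z(\hat a)+O(1),
\]
which is \eqref{eq:res}.
\end{proof}

\subsection{Large parameters}\label{ssec:Zlarge}

\begin{prop}\label{prop:Zgrowth}
\textup{(a)} If $(a,m,\tm)=t(a^0,m^0,\tm^0)$ with generic real $a^0,m^0,\tm^0$, then $Z_k=O(t^{5k})$ for every $n$.

\textup{(b)} On every special ray, every coefficient of $\log Z$ is $O(t)$.
\end{prop}

\begin{proof}
(a) In both cases $w\to1$ as $\phi\to\infty$. The weight is $O(t^2)$ near $\phi=\pm ta_i^0$, and it is $O(t^4)$ on the whole real line. For $|\phi|>\mathrm{const}\cdot t$ we have $w-1=O(t^2/\phi^2)$. So $\|w-1\|_1=O(t^5)$. The same bounds hold for $\zeta w$, and $Z_{1/2}=O(t^2)$. Now apply Lemma \ref{lem:cluster} with $w'=1$.

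(b) On the ray \eqref{eq:ray} the poles $\pm(a_i+\frac\ep2)$, $i\le n-1$, cancel, and
\[
w=w_0(\phi)\prod_{i=1}^{n-1}\frac{\phi^2-t^2c_i^2}{\phi^2-(tb_i-\frac\ep2)^2}.
\]
Here $w_0=\phi^2/(\phi^2-\frac{\ep^2}4)$ in the orthogonal case and $w_0=1$ in the symplectic case. The remaining poles move away from the real line as $t$ grows from $0$, so formula \eqref{eq:G} remains valid. We have $\|w\|_\infty=O(1)$ and $\|w-1\|_1=O(t)$. By Lemma \ref{lem:cluster}, $\log G[w]=O(t)$.

In the symplectic case we also have $Z_{1/2}=O(1)$ and $\|\zeta w-w\|_1=O(1)$. So $G[\zeta w]/G[w]=O(1)$ by the same lemma, and $\log Z=\log G[w]+O(1)$.
\end{proof}

\section{AGT relation}\label{sec:AGT}

\subsection{Proof of Theorem \ref{thm:main}}

We construct $u$ by induction on $k\in\frac12\Z_{>0}$. Suppose that $u$ has been chosen so that $Z^{(n)}$ and $u\overline\calF^{(n)}$ agree below order $x^k$ for all $n$. Let $D^{(n)}$ be the coefficient of $x^k$ in their difference. It is also the coefficient of $x^k$ in the difference of their logarithms. We must show that $D^{(n)}$ is a constant independent of $n$; adding it to $u_k$ then completes the induction.

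By Propositions \ref{prop:Fadm} and \ref{prop:Zadm}, the family $D^{(n)}$ satisfies (P1)--(P3). By (P4) and the induction hypothesis, it has no poles along $\alpha(a)=\ep$ for $n\ge3$.

\medskip\noindent\textbf{Step 1.} We show that for $n\ge3$ there are no poles along the hyperplanes $\pm a_i\pm a_j=c$. Each of them is Weyl conjugate to $H=\{a_1-a_2=c\}$ with $\Imm c\ge0$. Since $\Imm\ep_1/\Imm\ep_2$ is irrational, $\Imm c=\Imm\ep$ holds only for $c=\ep$. So there are no poles with $\Imm c\le\Imm\ep$.

Suppose that for all $n\ge3$ there are no poles with $\Imm c\le r\Imm\ep$, and let $r\Imm\ep<\Imm c\le(r+1)\Imm\ep$. Consider $D^{(n+1)}$, with the additional variables denoted by $a_0,m_0,\tm_0$, near a generic point of
\[
\Lambda=\{a_1-a_2=c,\ \ a_1-a_0=\ep\}.
\]
Only three hyperplanes of the form allowed by (P1) contain $\Lambda$. They are $H$, $a_1-a_0=\ep$ and $a_0-a_2=c-\ep$. The last two are not poles.

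Substitute $m_0=a_1-\frac\ep2$. By (P3) and the symmetry of the masses, $H$ is no longer a pole. So the resulting function is holomorphic near a generic point of $\Lambda$. Now put $a_0=a_1-\ep$ and $\tm_0=a_0-\frac\ep2$. Then $m_0=a_0+\frac\ep2$, so by (P2) we obtain $D^{(n)}$. Hence $D^{(n)}$ has no pole along $H$, and the claim follows by induction on $r$.

\medskip\noindent\textbf{Step 2.} The hyperplanes $H=\{2a_1=c\}$ are treated in the same way. There are no poles with $|\Imm c|\le\Imm\ep$. Suppose that there are none with $|\Imm c|\le r\Imm\ep$, and let $r\Imm\ep<\Imm c\le(r+1)\Imm\ep$. Take $\Lambda=\{2a_1=c,\ a_1-a_0=\ep\}$. Apart from $H$, it lies on two hyperplanes $a_1\pm a_0=\mathrm{const}$, which are not poles by Step 1, and on $2a_0=c-2\ep$. The last one is not a pole since $|\Imm(c-2\ep)|\le r\Imm\ep$. The substitutions of Step 1 show that $D^{(n)}$ has no pole along $H$.

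Thus $D^{(n)}$ is a polynomial for $n\ge3$.

\medskip\noindent\textbf{Step 3.} By Propositions \ref{prop:Fgrowth} and \ref{prop:Zgrowth}(a), the degree of $D^{(n)}$ in $(a,m,\tm)$ is at most $5k$. By (P2) it does not decrease with $n$. So it takes a constant value $d$ for large $n$. Assume that $d>0$, take $n$ large compared with $d$, and let $D^{\mathrm{top}}$ be the part of degree $d$.

For a vector $v$ put $\sigma(v)=\bigl(\sum_iv_i^{2j}\bigr)_{1\le j\le d/2}$. By Weyl invariance $d$ is even, and $D^{\mathrm{top}}$ is a polynomial in $\sigma(a),\sigma(m),\sigma(\tm)$. For large $n$ these quantities are algebraically independent.

By (P2), the restriction of $D^{\mathrm{top}}$ to $a_1=m_1=\tm_1=y$ does not depend on $y$. So the polynomial is unchanged when the same vector $(y^2,y^4,\dots,y^d)$ is added to all three arguments. Such vectors span $\C^{d/2}$. Therefore
\[
D^{\mathrm{top}}=Q\bigl(\sigma(m)-\sigma(a),\ \sigma(\tm)-\sigma(a)\bigr)
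\]
for some polynomial $Q\ne0$.

\medskip\noindent\textbf{Step 4.} On a special ray, the coefficient of $t^d$ in $D^{(n)}$ is
\begin{equation}\label{eq:top}
Q\bigl(\sigma(c_{\bar I})-\sigma(b_{\bar I}),\ \sigma(c_I)-\sigma(b_I)\bigr),
\end{equation}
where $\bar I$ is the complement of $I$. By Propositions \ref{prop:Fgrowth} and \ref{prop:Zgrowth}(b), $D^{(n)}=O(t^2)$ on every special ray. If $d>2$, then \eqref{eq:top} vanishes. When $I$ and $\bar I$ are both large, the arguments of $Q$ are algebraically independent. So $Q=0$, a contradiction.

If $d=2$, then $Q$ is linear, and it is symmetric by (P1). So $Q(\xi,\tilde\xi)=\lambda(\xi+\tilde\xi)$. For $I=\{1,\dots,n-1\}$ the same two propositions give $D^{(n)}=O(t)$. Then \eqref{eq:top} gives $\lambda\sum_i(c_i^2-b_i^2)=0$, so $\lambda=0$. This is again a contradiction.

Hence $D^{(n)}$ is a constant for large $n$. By (P2) it is the same constant for all $n\ge1$. This proves \eqref{eq:main}. Finally, in the symplectic case take $n=1$ and $m=\tm=0$. Then $Z$ and $\calF$ contain only integer powers of $x$, and so does $u$. \qed

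\begin{Remark}
In the orthogonal case with $n=1$ we have $Z_1=(2a^2+\ep^2)/8\kappa$ and $\calF_1=a^2/4\kappa$. In the symplectic case with $n=1$ we have
\[
\calF_1=\frac2{\kappa^2}\Bigl(m^2-\frac\kappa4\Bigr)\Bigl(\tm^2-\frac\kappa4\Bigr),\qquad Z_1=\calF_1+\frac{\ep^2}{8\kappa}.
\]
So in both cases $u=1+\frac{\ep^2}{8\kappa}x+O(x^2)$.
\end{Remark}

\subsection{Corollaries}

The partition function of the $SO(2n-1)$ theory with $2n-3$ flavours is $G[\phi^2p/Y]$, where $Y$ has $n-1$ Coulomb parameters and $p$ has $2n-3$ masses \cite{NS,MW}. This weight is the specialization of \eqref{eq:ZSO} at $a_n=0$, $\tm_{n-1}=\frac\ep2$. We obtain the relation for the remaining series of classical groups.

\begin{cor}
The partition function of the $SO(2n-1)$ theory with $2n-3$ flavours equals the right side of \eqref{eq:main} in the orthogonal case, with $a_n=0$ and $\tm_{n-1}=\frac\ep2$.
\end{cor}

Each side of \eqref{eq:main} has a property which is not visible on the other. The symmetry below is the enhancement of the flavour group expected from the gauge theory \cite{Tach}.

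\begin{cor}
The block $\calF$ is symmetric under all permutations of the masses, including those which mix $m$ and $\tm$. The coefficient $Z_k$ has poles only at $\alpha(a)=r\ep_1+s\ep_2$, where $\alpha$ is a root of the gauge group, $r,s\ge1$ and $\nu_\alpha rs\le k$.
\end{cor}

Finally we remove flavours. The coefficient $Z_k$ has degree at most $2k$ in each mass. Its coefficient of $m_f^{2k}$ is the $k$-th coefficient of the partition function without the flavour $f$, up to a normalization of the coupling.

The operator $W^{(j)}_0$ is at most quadratic in each boson, so $\omega_j(m)$ has degree at most $2$ in $m_f$. By \eqref{eq:Ward}, the component of level $k$ of $\psi_a(m)$ has degree at most $2k$ in $m_f$. By \eqref{eq:chain}, the coefficients of $m_f^{2k}$ form a Whittaker vector:
\[
R_k\psi=\delta_{k,1/2}\prod_{g\ne f}m_g\;\psi,\qquad W^{(j)}_k\psi=\delta_{k,1}\,\omega'_j\,\psi,\qquad k>0,
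\]
where $\omega_j'$ is the coefficient of $m_f^2$ in $\omega_j(m)$. Repeating this for other masses gives the further Whittaker vectors. We call the pairings of these vectors with each other, or with a chain vector, \emph{irregular blocks}. The prefactor in \eqref{eq:main} does not affect the top coefficients.

\begin{cor}
The partition functions of $SO(2n)$ with fewer than $2n-2$ flavours, of $SO(2n-1)$ with fewer than $2n-3$ flavours and of $Sp(n-1)$ with fewer than $2n$ flavours are equal to the corresponding irregular blocks of $W(D_n)$, with no prefactor.
\end{cor}

With no flavours, the cases $SO(2n)$ and $Sp(n-1)$ are the relations proposed in \cite{KMST}. The first of them was proved in geometric form in \cite{BFN}.

\section{Concluding remarks}\label{sec:disc}

\begin{itemize}
\item The conjecture of \cite{Tach,HKS} also covers linear quivers with alternating gauge groups $SO(2n)$ and $Sp(n-1)$. Theorem \ref{thm:V} defines the corresponding blocks as products of several operators $V$. We have not proved the relation for quivers. The half-hypermultiplets produce poles which a real contour does not separate in the required way, so Section \ref{sec:inst} does not apply as it stands.

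\item We have not found $u$ in closed form. Its first coefficient suggests that $u=(1-x)^{\ep^2/8\ep_1\ep_2}$. By Theorem \ref{thm:main} this is a question about $n=1$ only.

\item Bershtein and Shchechkin \cite{BS} asked for bilinear equations on $W$-algebra blocks and for the corresponding $\tau$~functions. At $\ep=0$ one expects Fourier series of the blocks \eqref{eq:F} to be $\tau$~functions of orthogonal Fuchsian systems with two reflections among the four monodromies. Theorem \ref{thm:main} would then express these $\tau$~functions through the integrals \eqref{eq:ZSO} and \eqref{eq:ZSp}.

\item Our proof does not construct the twist operator geometrically. It would be interesting to realize $V$ as a correspondence between the Uhlenbeck spaces of $SO(2n)$ and $Sp(n-1)$.
\end{itemize}

\appendix

\section{Proof of formula \eqref{eq:rho} for conformal blocks}\label{app}

Let $\alpha=e_1-e_2$, and let $\rho$ be the residue of $\calF_1$ with respect to $\alpha(a)-\ep$. On the hyperplane we have $\phi_0=a_1-\frac\ep2=a_2+\frac\ep2$. We use properties (P1)--(P3) of the blocks, which were proved without this appendix.

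Let $N$ be the number of entries of $m$. By \eqref{eq:Ward}, $V(u,|m\ra)$ has degree at most $2N$ in $m$ for $u$ of level one. By (P3) and (P1), $\rho$ vanishes whenever one of the masses equals $\pm\phi_0$. Hence $\rho=C(a)\,p(\phi_0)$, where $C$ does not depend on the masses. By (P2) applied to $a_3,a_4,\dots$, the product $C(a)Y'(\phi_0)$ depends neither on these variables nor on $n$. So we may assume that $a=(a_1,a_2)$. This means $n=2$ in the orthogonal case and $n=3$ in the symplectic case.

Near a generic point of the hyperplane, $M_a$ is isomorphic to both $M^\alpha_a$ and $M^\alpha_{a^*}$. The Shapovalov form is the pairing of these two modules. On level one, the vectors $L^\alpha_{-1}|a^*\ra$ and $L^\alpha_{-1}|a\ra$ pair to $(\alpha(a)^2-\ep^2)/2\kappa$. They are orthogonal to the descendants of the other bosons, and on those the pairing is nondegenerate.

Write $\la X\ra=(|a^*\ra,X\psi_a(m))$, and put $\lambda(\phi_0,m)=\la L_1^\alpha\ra$. The module $M^\alpha_{a^*}$ coincides with the module of momentum $(-a_2,-a_1)$. This point lies on the same hyperplane, with $\phi_0$ replaced by $-\phi_0$. Therefore
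\begin{equation}\label{eq:A1}
\rho=\frac\kappa\ep\,\lambda(\phi_0,m)\,\lambda(-\phi_0,\tm),\qquad\lambda(\phi_0,m)=\frac\ep\kappa\,\la J^1_1-J^2_1\ra,
\end{equation}
where the second formula follows from \eqref{eq:L}.

It suffices to compute $\rho$ for $m_1=\phi_0+\ep$ and $\tm_1=-\phi_0+\ep$. Then $m_1=a_1+\frac\ep2$, so \eqref{eq:EV} applies. It gives $\la J^1_1\ra=\frac\ep2$, and $j=\la J^2_1\ra$ can be computed in rank $n-1$. Put $p_m=\prod_f(\phi_0^2-m_f^2)$. Its first factor is $-\ep(2\phi_0+\ep)$.

\medskip\noindent\textbf{Orthogonal case.} In rank one $R=J^2$, and \eqref{eq:chain} gives $j=-a_2/2$. So
\[
\lambda(\phi_0,m)=\frac{\ep(2\phi_0+\ep)}{4\kappa}=-\frac{p_m}{4\kappa}.
\]
By \eqref{eq:A1}, $\rho=p(\phi_0)/16\kappa\ep$, as required.

\medskip\noindent\textbf{Symplectic case.} We work in rank two, with the bosons $J^2,J^3$ and the masses $m_2,m_3$. It is enough to keep the terms of degree four in these masses; we write $\approx$ for equality of such terms. Put $\mu=m_2m_3$ and $s=\la J^3_{1/2}J^3_{1/2}\ra$.

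The first equation in \eqref{eq:chain} with $k=\frac12$, taken on levels $0$ and $\frac12$, gives by \eqref{eq:Rk}
\[
\phi_0\la J^3_{1/2}\ra=\mu,\qquad\phi_0\,s+\frac\kappa2\,j\approx\frac{\mu^2}{\phi_0}.
\]
In rank two, $W^{(1)}$ is a multiple of the stress tensor:
\[
W^{(1)}_1=\sum_l\bigl(J^2_lJ^2_{1-l}+J^3_{l-1/2}J^3_{3/2-l}\bigr)+2\ep J^2_1.
\]
Since $\omega_1$ has degree two, the second equation in \eqref{eq:chain} gives $(2\phi_0+\ep)j+s\approx0$. Eliminating $s$, we find
\[
j\approx-\frac{\mu^2}{2\phi_0(\phi_0+\frac{\ep_1}2)(\phi_0+\frac{\ep_2}2)},\qquad
\lambda(\phi_0,m)\approx-\frac{p_m}{4\kappa\,\phi_0(\phi_0+\frac\ep2)(\phi_0+\frac{\ep_1}2)(\phi_0+\frac{\ep_2}2)}.
\]
By \eqref{eq:A1}, $\rho=p(\phi_0)/\bigl(16\kappa\ep\,\Theta(\phi_0)\bigr)$. This proves \eqref{eq:rho}.

\end{document}
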